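\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\baire}{\mathcal{N}}
\newcommand{\inv}{^{-1}}
\newcommand{\fr}{{}^\smallfrown}
\newcommand{\ip}[1]{\langle {#1} \rangle}
\newcommand{\sm}{\smallsetminus}
\newcommand{\res}{\upharpoonright}
\newcommand{\s}[1]{\mathcal{{#1}}}
\newcommand{\csp}{\mathrm{CSP}_B}
\newcommand{\red}{\operatorname{red}}
\newcommand{\bPi}{\mathbf{\Pi}}
\newcommand{\bSigma}{\mathbf{\Sigma}}

\title{An Exact Criterion for $\Delta^1_1$ Effectivization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Thornton showed that Borel covers by sets with an independence property and a closure property can be replaced by $\Delta^1_1$ covers. These properties describe homomorphisms into two-element Horn structures. We determine exactly which finite structures have such an effectivization theorem: those whose finite constraint satisfaction problem is decided by a bounded number of parallel rounds of singleton arc consistency. This condition is decidable, and it holds whenever there is a near unanimity polymorphism. For every other finite structure the Borel homomorphism problem is $\bSigma^1_2$-complete, already for locally countable instances. This proves two conjectures of Thornton, including the dichotomy between $\bPi^1_1$ and $\bSigma^1_2$-complete problems. We also give a three-element structure of bounded width on the hard side, which refutes a conjecture of Greb\'ik and Vidny\'anszky.
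\end{abstract}

\section{Introduction}

A problem in Borel combinatorics is effectivizable if each of its $\Delta^1_1$ instances with a Borel solution has a $\Delta^1_1$ solution. Countable coloring of graphs is effectivizable \cite{KST}, while Borel $3$-colorability is $\bSigma^1_2$-complete \cite{TV}. Thornton \cite[Lemma 3.4 and Theorem 3.5]{eff} traced many positive results to one theorem, which effectivizes countable covers by sets with an independence property and a closure property, and he left open how much further that theorem extends. The indicator functions of such sets are the homomorphisms from a $\Sigma^1_1$ structure into a Horn structure on $\{0,1\}$. In this paper we allow an arbitrary finite target structure $\s D$, and we find the exact range of the theorem.

Write $\csp(\s D)$ for the set of codes of Borel structures with a Borel homomorphism to $\s D$. In later work \cite{csp}, Thornton proved effectivization when $\s D$ has width 1 or a dual discriminator polymorphism, and $\bSigma^1_2$-completeness when $\s D$ has no Taylor polymorphism. He conjectured that $\csp(\s D)$ is always $\bPi^1_1$ or $\bSigma^1_2$-complete, and that it is $\bPi^1_1$ exactly when it is effectivizable \cite[Conjectures 1.10 and 1.18]{csp}. He also asked whether bounded width implies effectivization \cite[Problem 1.14]{csp}. Greb\'ik and Vidny\'anszky \cite{GV} proved $\bSigma^1_2$-completeness for linear equations over finite fields, and hence for all structures without bounded width. They conjectured that all the remaining problems are $\bPi^1_1$. The problem of locating the dividing line is restated in \cite[Q5]{MW}.

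We say that $\s D$ has finite depth if some fixed number of parallel rounds of singleton arc consistency refutes every unsolvable finite instance (Definition \ref{depth}). Our main result, Theorem \ref{main}, is that \emph{$\s D$ is effectivizable if and only if it has finite depth, that $\csp(\s D)$ is then $\bPi^1_1$, and that $\csp(\s D)$ is $\bSigma^1_2$-complete otherwise}. So both of Thornton's conjectures hold. Finite depth is strictly stronger than bounded width, so his question has a negative answer and the conjecture of Greb\'ik and Vidny\'anszky fails.

For the positive half, we iterate the Gandy--Harrington argument of \cite{eff} to carry out finitely many rounds of the algorithm with $\Delta^1_1$ witnesses. The Graham--Rothschild theorem then supplies a finite rule that converts the witnesses into a solution. This step is related to Zhuk's use of the Hales--Jewett theorem for singleton algorithms \cite{Zhuk}, and the words we color are a graded form of the skeletal matrices of Ciardo and \v Zivn\'y \cite{CZ}. For the negative half, we turn one sufficiently slow finite refutation into a family of gadgets that can be nested indefinitely. As in \cite{GV}, each gadget is a version of $G_0$ whose levels are controlled by other variables. Our reduction is from the Borel uniformization problem used by Adams and Kechris \cite{AK}.

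Section \ref{examples} defines depth and works out three examples. Section \ref{general} proves effectivization of solutions and of countable covers for structures of finite depth (Theorems \ref{effective} and \ref{covers}). In Section \ref{applications} we recover Thornton's covering theorem and treat all structures with a near unanimity polymorphism (Theorem \ref{nu}). The last section proves the converse and draws the consequences, including hardness for a three-element structure of bounded width (Corollary \ref{counterexample}).

\subsection{Conventions and Notation}

Throughout, $\s D$ is a relational structure with finite nonempty domain $D$ and finite signature. An instance is a structure $\s X$ in the same signature, with domain $X$. Its elements are variables, and its constraints are the pairs $(R,\mathbf x)$ with $\mathbf x\in R^{\s X}$. A variable may be repeated in $\mathbf x$. A solution is a homomorphism to $\s D$, and a polymorphism is a solution of a finite power of $\s D$. The degree of a variable is the number of constraints in which it occurs, and an instance is locally countable if all degrees are countable.

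An instance on $\baire=\omega^\omega$ is Borel, $\Delta^1_1$, or $\Sigma^1_1$ if its relations are. Instances on other recursively presented spaces are moved to $\baire$ by a $\Delta^1_1$ injection. We call $\s D$ \textbf{effectivizable} if every $\Delta^1_1$ instance with a Borel solution has a $\Delta^1_1$ solution. The set $\csp(\s D)$ is always $\bSigma^1_2$.

A relation $Q\subseteq D^r$ is \textbf{definable} if it is the set of restrictions of the solutions of some finite instance to $r$ distinct variables. We may use definable relations as constraints, since each such constraint can be replaced by its own copy of the defining instance. This does not affect Borel solvability.

We use the following standard facts; see \cite{HMS, Mos}. The Gandy--Harrington topology on $\baire^r$, generated by the $\Sigma^1_1$ sets, is Baire and refines the usual topology. The projections $\pi_i$ are continuous and open for these topologies, so they pull comeager sets back to comeager sets. The class $\Pi^1_1$ is closed under existential quantification over $\Delta^1_1$ objects. Finally, suppose $W$ is $\Sigma^1_1$, $Q$ and $I\subseteq\omega$ are $\Pi^1_1$, and $(\forall x\in W)(\exists e\in I)\,Q(x,e)$. Then the same holds with a $\Delta^1_1$ subset of $I$ in place of $I$. We refer to this as \textbf{selection}.

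For background on bounded width and pp constructions see \cite{survey}. The facts we need are stated where they are used.

\section{First examples}\label{examples}

\begin{dfn}
For an $r$-ary symbol $R$, a tuple $(S_1,\dots,S_r)$ of subsets of $D$ is \textbf{$R$-consistent} if
\[\pi_i\big(R^{\s D}\cap (S_1\times\dots\times S_r)\big)=S_i\quad\mbox{for all }i.\]
A \textbf{list assignment} on $\s X$ is a map $L:X\to\s P(D)$, which we identify with a subset of $X\times D$. It is \textbf{consistent} if $(L(x_1),\dots,L(x_r))$ is $R$-consistent for every constraint $(R,\mathbf x)$. It is \textbf{total} if no $L(x)$ is empty.
\end{dfn}

A union of consistent list assignments is consistent. On a connected instance, a consistent list assignment is either empty or total.

\begin{dfn}\label{depth}
For a finite instance $\s X$, let $U_0(x)=D$ and
\[U_{j+1}(x)=\{a: L(x)=\{a\}\mbox{ for some consistent }L\subseteq U_j\}.\]
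We say $\s X$ \textbf{survives $k$ rounds} if $U_k$ is total. The \textbf{depth} of $\s D$ is the least $k\geq 1$ such that every finite instance surviving $k$ rounds has a solution. It is infinite if there is no such $k$.
\end{dfn}

The $U_j$ decrease, and each contains the graph of every solution. Iterating until they stabilize is the singleton arc consistency algorithm \cite{CDG, Kozik}, and a single round is the peek arc consistency of Bodirsky and Chen \cite{BC}.

Our first example is the setting of \cite{eff}. Recall that $\s D$ has width 1 if every finite instance with a total consistent list assignment has a solution.

\begin{prop}\label{horn}
Structures of width 1 have depth 1. This includes every structure on $\{0,1\}$ whose relations are closed under coordinatewise minimum.
\end{prop}
\begin{proof}
If $U_1$ is total, so is the union of all consistent list assignments. For the second statement, let $L$ be total and consistent. For each constraint $(R,\mathbf x)$, the coordinatewise minimum of $R^{\s D}\cap\prod_i L(x_i)$ is $(\min L(x_i))_i$. So $x\mapsto\min L(x)$ is a solution.
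\end{proof}

The second example is a $2$-coloring problem in which an uncolored vertex can switch on further edges.

\begin{prop}\label{three}
Let $\s D_3$ have domain $\{-1,0,1\}\subseteq\Z$, the unary relations $\{0\}$ and $\{-1,1\}$, and the ternary relation
\[Q=\{(a,b,c): c=0\rightarrow a+b=0\}.\]
Then $\s D_3$ has bounded width and infinite depth.
\end{prop}
\begin{proof}
For $n\geq3$, let $w(a_1,\dots,a_n)$ be the sign of $\sum_i a_i$ if this sum is nonzero. Otherwise let it be the first nonzero $a_i$, or $0$ if there is none. Then $w(-\mathbf a)=-w(\mathbf a)$, and $w(\mathbf a)=0$ only for $\mathbf a=\mathbf 0$. It follows that $w$ is a polymorphism. It is idempotent, and its value on $(a,\dots,a,b,a,\dots,a)$ does not depend on the position of $b$. Having such weak near unanimity polymorphisms in all arities $n\geq 3$ implies bounded width \cite{BK, survey}.

Now consider the instance with constraints
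\[x_0\in\{0\},\qquad Q(x_{i+1},x_{i+1},x_i)\quad(i<n),\qquad x_n\in\{-1,1\}.\]
A solution would vanish at every $x_i$, so there is none. For $1\leq l\leq n$, let $L_l(x_i)$ be $\{0\}$ for $i<l$ and $\{-1,1\}$ for $i\geq l$. This is consistent, and it remains so if the list of one $x_i$ with $i>l$ is shrunk to a singleton. By induction on $j$, we have $L_l\subseteq U_j$ whenever $j<l\leq n$. Indeed, if $j+1<l$, then $L_l$ itself puts its zero values in $U_{j+1}$, and shrinkings of $L_{l-1}$ do the same for its nonzero values. So the instance survives $n-1$ rounds.
\end{proof}

The last example will let us treat linear equations by the same method.

\begin{prop}\label{linear}
For a prime $p$, let $\s A_p$ be $\Z/p\Z$ with the relations
\[R_c: x-y+z=c\quad(c=0,1),\qquad E: x-y+z=x'-y'+z'.\]
For every $k$, some finite instance of $\s A_p$ survives $k$ rounds but does not survive all rounds.
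\end{prop}
\begin{proof}
Let $n=2k$ and impose $R_0(x_0,x_0,x_0)$, $R_1(x_n,x_n,x_n)$, and
\[E(x_i,x_i,x_i,x_{i+1},x_{i+1},x_{i+1})\quad(i<n).\]
By induction $U_{i+1}(x_i)\subseteq\{0\}$. Since $U_1(x_n)\subseteq\{1\}$, we get $U_{n+1}(x_n)=\emptyset$.

Suppose each list of $L$ is a singleton or all of $\Z/p\Z$, adjacent singletons agree, $0\in L(x_0)$, and $1\in L(x_n)$. Then $L$ is consistent. For $j\leq k$, let $W_j(x_i)$ be $\{0\}$ for $i<j$, $\{1\}$ for $i>n-j$, and $\Z/p\Z$ otherwise. If $j<k$ and $a\in W_{j+1}(x_i)$, then shrinking $W_j(x_i)$ to $\{a\}$ gives an assignment of the kind just described. So $W_j\subseteq U_j$ for $j\leq k$, by induction.
\end{proof}

\section{General Results}\label{general}

We first show that, when $\s D$ has finite depth, a solution can be read off at each variable separately from the lists that witness survival. Fix $k\geq1$ and let $\Sigma=\s P(D)^k$. We write a letter $S\in\Sigma$ as $(S^0,\dots,S^{k-1})$.

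\begin{dfn}
For $N\leq\omega$, a word $w\in\Sigma^N$ is \textbf{graded} if
\begin{enumerate}
\item $w(n)^{k-1}$ is a singleton for some $n$, and
\item whenever $j<k-1$ and $a\in w(n)^{j+1}$, there is $n'$ with $w(n')^j=\{a\}$.
\end{enumerate}
Let $\s F_N$ be the instance on the graded words of length $N$ in which $R(w_1,\dots,w_r)$ holds if and only if $(w_1(n)^j,\dots,w_r(n)^j)$ is $R$-consistent for all $n$ and $j$. The \textbf{reduction} $\red(w)$ is the finite word obtained by keeping only the first occurrence of each letter of $w$.
\end{dfn}

There are finitely many reductions, and whether $w$ is graded depends only on $\red(w)$. Let $m=|\Sigma|^{r}$, where $r\geq1$ bounds the arities of $\s D$.

\begin{lem}\label{rounding}
The following are equivalent:
\begin{enumerate}
\item $\s D$ has depth at most $k$;
\item $\s F_m$ has a solution of the form $g\circ\red$;
\item $\s F_\omega$ has a solution of the form $g\circ\red$.
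\end{enumerate}
\end{lem}
\begin{proof}
Assume (1). For finite $N$, each map $w\mapsto w(n)^j$ is a consistent list assignment on $\s F_N$. By induction on $j$ and the second clause in the definition of graded words, it is contained in $U_j$. The first clause then shows that $U_k$ is total. So $\s F_N$ has a solution.

A surjection $\tau:N\to l$ is rigid if $\min\tau\inv(i)$ increases with $i$. The Graham--Rothschild theorem \cite{GR} says that for $l\leq M$ and any $c$ there is $N$ with the following property. For every $c$-coloring of the rigid surjections $N\to l$, there is a rigid surjection $\sigma:N\to M$ such that the maps $\tau\circ\sigma$, for rigid $\tau:M\to l$, all have the same color.

The words with a given reduction $e$ are exactly the words $e\circ\tau$ with $\tau$ a rigid surjection onto $|e|$, and rigid surjections are closed under composition. So, applying the theorem once for each $e$, we find a finite $N$ such that every $\chi:\Sigma^N\to D$ admits a surjection $\sigma:N\to m$ for which $\chi(w\circ\sigma)$ depends only on $\red(w)$, for $w\in\Sigma^m$. Take $\chi$ to extend a solution of $\s F_N$. Since $w\mapsto w\circ\sigma$ is a homomorphism from $\s F_m$ to $\s F_N$, we get (2).

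Let $g$ be as in (2). Every graded reduction is the reduction of a word of length $m$, so $g\circ\red$ is defined on $\s F_\omega$. Given a constraint $R(w_1,\dots,w_q)$ of $\s F_\omega$, keep only the positions $n$ at which the column $(w_1(n),\dots,w_q(n))$ occurs for the first time. There are at most $m$ of them. Repeat the last column until there are exactly $m$. The result is a constraint of $\s F_m$ whose words have the same reductions as before. This gives (3).

Finally, assume (3) and let $\s X$ survive $k$ rounds. For $j<k$, enumerate the consistent list assignments contained in $U_j$ as $\ip{L^j_n:n\in\omega}$, with repetitions. Then
\begin{equation}\label{word}
w_x(n)=(L^0_n(x),\dots,L^{k-1}_n(x))
\end{equation}
defines a homomorphism $x\mapsto w_x$ from $\s X$ to $\s F_\omega$. So $\s X$ has a solution.
\end{proof}

It remains to build a $\Delta^1_1$ homomorphism into $\s F_\omega$. For the rest of this section, category refers to the Gandy--Harrington topologies. We will need less than a Borel solution.

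\begin{dfn}
A \textbf{generic solution} of a $\Sigma^1_1$ instance $\s X$ is a Borel map $f:\baire\to D$ such that, for each $r$-ary symbol $R$, the set $\{\mathbf x\in R^{\s X}: f(\mathbf x)\notin R^{\s D}\}$ is meager in $\baire^r$. We say $f$ \textbf{avoids} $M\subseteq\baire\times D$ if $(x,f(x))\notin M$ for comeager many $x$.
\end{dfn}

The next lemma is Thornton's argument \cite[Lemma 3.4]{eff}, applied to the closure property given by arc consistency.

\begin{lem}\label{lists}
If a generic solution $f$ of a $\Sigma^1_1$ instance avoids a $\Sigma^1_1$ set $M$, then there is a total consistent $\Delta^1_1$ list assignment disjoint from $M$.
\end{lem}
\begin{proof}
For a symbol $R$, a coordinate $i$, and $d\in D$, let
\[Z_{R,i,d}=\{\mathbf x\in R^{\s X}: (\forall \mathbf a\in R^{\s D})\;[a_i=d\rightarrow(\exists l)\,(x_l,a_l)\in M]\}.\]
Let $M^+$ be the union of $M$ and the sets $\pi_i(Z_{R,i,d})\times\{d\}$. It is $\Sigma^1_1$, uniformly in $M$.

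We claim $f$ avoids $M^+$. Otherwise, by the Baire property, $f$ equals $d$ on a comeager part of some nonempty $\Sigma^1_1$ set $A\subseteq\pi_i(Z_{R,i,d})$. The nonempty open set $Z_{R,i,d}\cap\pi_i\inv(A)$ then contains some $\mathbf x$ with $f(x_i)=d$, $f(\mathbf x)\in R^{\s D}$, and $(x_l,f(x_l))\notin M$ for all $l$. This contradicts the definition of $Z_{R,i,d}$.

Let $M_\infty$ be the union of $M,M^+,M^{++},\dots$. It is $\Sigma^1_1$, $f$ avoids it, and $M_\infty^+=M_\infty$. The set $\{x:\{x\}\times D\subseteq M_\infty\}$ is open and meager, so it is empty. Consider the property
\[\Theta(Y,Y')\;:\Leftrightarrow\; Y^+\cap Y'=\emptyset\mbox{ and }(\forall x)\;\{x\}\times D\not\subseteq Y.\]
It is $\Pi^1_1$ on $\Sigma^1_1$, hereditary, and preserved by increasing unions in each variable. It holds of $M_\infty$ and its complement. By the second reflection theorem \cite[Lemma 1.4]{HMS}, it holds of some $\Delta^1_1$ set $Y\supseteq M_\infty$ and its complement $L$. The two clauses of $\Theta(Y,L)$ say that $L$ is consistent and total.
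\end{proof}

\begin{thm}\label{effective}
Suppose $\s D$ has finite depth. Every $\Sigma^1_1$ instance with a generic solution has a $\Delta^1_1$ solution. In particular, $\s D$ is effectivizable.
\end{thm}
\begin{proof}
Let $k$ be the depth and let $f$ be a generic solution. Set $V_0=\baire\times D$. Given $V_j$, let $\s L_j$ be the family of total consistent $\Delta^1_1$ list assignments contained in $V_j$, and let
\[V_{j+1}=\{(x,a):(\exists L\in\s L_j)\;L(x)=\{a\}\}.\]
By induction, $V_j$ is $\Pi^1_1$ and $\s L_j$ is $\Pi^1_1$ in the codes.

We show by induction that $f$ avoids the complement $V_j^c$. Suppose this holds for $j$, and that $f$ equals $a$ on a comeager part of a nonempty $\Sigma^1_1$ set $A$. Then $f$ avoids
\[V_j^c\cup\big(A\times(D\sm\{a\})\big).\]
Lemma \ref{lists} gives $L\in\s L_j$ with $L(x)=\{a\}$ for all $x\in A$, so $A\times\{a\}\subseteq V_{j+1}$. There are countably many such sets $A$, and their union is dense and open. So $f$ avoids $V_{j+1}^c$.

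By Lemma \ref{lists} again, there is $G_k\in\s L_k$. We now work downward. Given a $\Delta^1_1$ set $G_{j+1}\subseteq V_{j+1}$, selection gives a $\Delta^1_1$ sequence $\ip{L^j_n:n\in\omega}$ in $\s L_j$ such that
\[(\forall (x,a)\in G_{j+1})(\exists n)\;L^j_n(x)=\{a\}.\]
Put $G_j=\bigcup_n L^j_n$, a $\Delta^1_1$ subset of $V_j$. With these sequences, each word $w_x$ in (\ref{word}) is graded, and $x\mapsto w_x$ is a $\Delta^1_1$ homomorphism into $\s F_\omega$. For $g$ as in Lemma \ref{rounding}, the map $x\mapsto g(\red(w_x))$ is a solution. It is $\Delta^1_1$ because $g$ has finite domain.
\end{proof}

\begin{cor}\label{pi}
If $\s D$ has finite depth, then $\csp(\s D)$ is $\Pi^1_1$.
\end{cor}
\begin{proof}
The theorem relativizes. So a Borel code $c$ lies in $\csp(\s D)$ if and only if the instance it codes has a $\Delta^1_1(c)$ solution.
\end{proof}

Because we allowed generic solutions, we also get the theorem for countable covers.

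\begin{thm}\label{covers}
Suppose $\s D$ has finite depth, $C\subseteq D$ is one of its unary relations, $\s X$ is a $\Sigma^1_1$ instance, and $W\subseteq\baire$ is $\Sigma^1_1$. If there are Borel solutions $\ip{f_n:n\in\omega}$ of $\s X$ with $W\subseteq\bigcup_n f_n\inv(C)$, then there is a $\Delta^1_1$ sequence of $\Delta^1_1$ solutions with the same property.
\end{thm}
\begin{proof}
By Theorem \ref{effective}, $\s X$ has at least one $\Delta^1_1$ solution. By selection, it is enough to show that the $\Sigma^1_1$ set
\[W'=W\sm\bigcup\{f\inv(C): f\mbox{ is a $\Delta^1_1$ solution of }\s X\}\]
is empty. If it is not, then some $f_n$ takes values in $C$ on a comeager part of a nonempty $\Sigma^1_1$ set $A\subseteq W'$. Add to $\s X$ the constraint $C(x)$ for each $x\in A$. The new instance is $\Sigma^1_1$ and has $f_n$ as a generic solution, so it has a $\Delta^1_1$ solution. This contradicts $A\subseteq W'$.
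\end{proof}

\section{Applications}\label{applications}

We first check that Thornton's covering theorem is a case of depth 1. Suppose $\phi$ and $\psi$ are $\Delta^1_1$, and
\begin{align*}
\Phi(A)&\Leftrightarrow\neg(\exists \mathbf x\in A^k)(\exists y)\,\phi(\mathbf x,y),\\
\Psi(A)&\Leftrightarrow(\forall \mathbf x\in A^l)(\forall y,z)\,[\psi(\mathbf x,y,z)\rightarrow z\in A].
\end{align*}
Equip $\{0,1\}$ with the relations $\neg(a_1\wedge\dots\wedge a_k)$, $(a_1\wedge\dots\wedge a_l)\rightarrow b$, and $C=\{1\}$. Interpret them on $\baire$ as $(\exists y)\,\phi$, $(\exists y)\,\psi$, and $\emptyset$. The solutions are the indicator functions of the sets satisfying $\Phi\wedge\Psi$. So Proposition \ref{horn} and Theorem \ref{covers} effectivize countable covers by such sets.

To go beyond depth 1 we need to describe one round by a finite gadget. This is the usual unfolding of an instance into a tree, and it is also the basis of the next section. Given a homomorphism $\rho:\s T\to\s X$, say that $v$ lies \textbf{over} $\rho(v)$. A solution $g$ of $\s T$ is \textbf{within} a list assignment $U$ on $\s X$ if $g(v)\in U(\rho(v))$ for all $v$.

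\begin{lem}\label{unfold}
For each variable $x$ of a finite instance $\s X$, there are a finite instance $\s T_x$, a homomorphism $\rho:\s T_x\to\s X$, and a root over $x$, such that:
\begin{enumerate}
\item[(a)] If $L$ is consistent, $v\in T_x$, and $d\in L(\rho(v))$, then $\s T_x$ has a solution $g$ within $L$ with $g(v)=d$.
\item[(b)] If $\s T_x$ has a solution within $U$ with value $a$ at the root, then there is a consistent $L\subseteq U$ with $a\in L(x)$.
\item[(c)] $a\in U_{j+1}(x)$ if and only if $\s T_x$ has a solution within $U_j$ with value $a$ at every variable over $x$.
\end{enumerate}
Moreover, every set $U_j(x)$ is definable.
\end{lem}
\begin{proof}
Let $\s T^0_y$ be a single root. To form $\s T^{n+1}_y$, start with a root over $y$. For each constraint $(R,\mathbf x)$ and each $i$ with $x_i=y$, add an $R$-constraint that has this root in position $i$ and the root of a new copy of $\s T^n_{x_l}$ in each position $l\neq i$. Let $\s T_x=\s T_x^{|X||D|}$. Its incidence graph is a tree and no constraint repeats a variable. So (a) follows by extending $g$ outward from $v$, one constraint at a time.

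For (b), let $U^{(n)}(y)$ be the set of root values of solutions of $\s T^n_y$ within $U$. Then $U^{(0)}=U$. Also, $U^{(n+1)}(y)$ consists of those $d\in U(y)$ such that, whenever $(R,\mathbf x)$ is a constraint with $x_i=y$, some $\mathbf a\in R^{\s D}$ has $a_i=d$ and $a_l\in U^{(n)}(x_l)$ for $l\neq i$. This recursion is monotone, so the $U^{(n)}$ decrease and reach a fixed point by stage $|X||D|$. The fixed point is consistent, which proves (b).

The forward direction of (c) follows from (a). For the converse, apply (b) to $U_j$ with the list of $x$ shrunk to $\{a\}$. Definability follows from (c) by induction: identify the variables over $x$, and attach to each $v$ an instance defining $U_j(\rho(v))$.
\end{proof}

An operation $\varphi$ of arity at least $3$ is a \textbf{near unanimity} operation if it returns $a$ whenever all but at most one of its arguments equal $a$. Majority operations, and in particular the dual discriminator, are examples. For sets $C\subseteq B$ closed under $\varphi$, say $C$ \textbf{absorbs} $B$ if $\varphi$ returns an element of $C$ whenever all its arguments are in $B$ and at most one is outside $C$.

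We use the following theorem of Barto, Kozik, and Willard \cite{BKW}. Let $\varphi$ be an idempotent operation on a finite nonempty set $A$, and let $C\subseteq B\subseteq A^n$ be closed under $\varphi$. If $C$ absorbs $B$, $C$ projects onto $A$ in each coordinate, and $B$ contains all constant tuples, then $C$ contains a constant tuple. The argument below adapts their proof of bounded pathwidth duality, which extends work of Dalmau and Krokhin \cite{DK}.

\begin{thm}\label{nu}
If $\s D$ has a near unanimity polymorphism $\varphi$, then $\s D$ has depth at most $|D|$. So $\s D$ is effectivizable and $\csp(\s D)$ is $\Pi^1_1$.
\end{thm}
\begin{proof}
Let $\s X$ survive $|D|$ rounds. We may assume it is connected. For each $x$ there is $j(x)<|D|$ with $U_{j(x)}(x)=U_{j(x)+1}(x)$. We choose values $f(x)$ one at a time, in order of nonincreasing $j(x)$. After treating $x$, we require a total consistent $L\subseteq U_{j(x)}$ with $L(y)=\{f(y)\}$ for every $y$ treated so far. At the end, $f$ is a solution.

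Suppose $x$ is next, and put $j=j(x)$. Let $W$ be $U_j$ with the list of each treated $y$ shrunk to $\{f(y)\}$, and let $L$ be the largest consistent assignment contained in $W$. It is total. This follows from the previous step or, at the first step, from $U_{j+1}(x)\neq\emptyset$. The lists of $U_j$ are definable, so they and the lists of $W$ are closed under $\varphi$. By Lemma \ref{unfold}(a,b), $A=L(x)$ is the set of root values of solutions of $\s T_x$ within $W$. So it too is closed under $\varphi$.

Consider the solutions of $\s T_x$ whose values over $x$ lie in $A$, and restrict them to the variables over $x$. Let $B$ be the set of tuples arising from solutions within $U_j$, and $C$ the set arising from solutions within $W$. By near unanimity, $C$ absorbs $B$. By (a), $C$ projects onto $A$ in each coordinate. By (c) and $A\subseteq U_j(x)=U_{j+1}(x)$, $B$ contains all constant tuples. So $C$ contains some $(a,\dots,a)$. Put $f(x)=a$, and apply (b) to $W$ with the list of $x$ shrunk to $\{a\}$. The resulting consistent assignment is nonempty, hence total.
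\end{proof}

\section{The dichotomy}

We now show that the hypothesis of Theorem \ref{effective} cannot be weakened. Put $K(\s D)=2\cdot3^{|D|}$.

\begin{thm}\label{main}
For every finite structure $\s D$, the following are equivalent:
\begin{enumerate}
\item $\s D$ has depth at most $K(\s D)$;
\item $\s D$ has finite depth;
\item $\s D$ is effectivizable;
\item $\csp(\s D)$ is $\bPi^1_1$;
\item $\csp(\s D)$ is not $\bSigma^1_2$-complete.
\end{enumerate}
If these fail, then (3) and (5) fail already for locally countable instances.
\end{thm}

From here on, category refers to the usual Polish topologies.

\subsection{Choosing branches}

\begin{dfn}
Say $\s D$ \textbf{codes branches} if there are locally countable instances $\s Y(S)$, indexed by the trees $S$ on $\omega$ and $\Delta^1_1$ uniformly in $S$, with the following property. For every Borel family of trees $\ip{S_z:z\in\baire}$, the disjoint union $\bigsqcup_z\s Y(S_z)$ has a Borel solution if and only if there is a Borel map $b$ with $b(z)\in[S_z]$ for all $z$.
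\end{dfn}

The $\bSigma^1_2$-completeness of Borel uniformization, which underlies the next lemma, is known from Adams and Kechris \cite{AK}, where the argument is credited to Steel. We include a proof of the form we need.

\begin{lem}\label{branches}
If $\s D$ codes branches, then $\s D$ is not effectivizable and $\csp(\s D)$ is $\bSigma^1_2$-complete. Both are witnessed by the instances $\s Y(S)$ and their disjoint unions.
\end{lem}
\begin{proof}
Taking a constant family, we see that $\s Y(S)$ has a Borel solution if and only if $S$ is ill-founded. Among indices for primitive recursive trees, ill-foundedness is not $\Pi^1_1$, whereas the existence of a $\Delta^1_1$ solution of $\s Y(S)$ is. So $\s D$ is not effectivizable.

Let $A\subseteq\baire$ be $\bSigma^1_2$. Choose nonempty trees $T(x,y)$, continuous in $(x,y)$, such that $x\in A$ if and only if some $T(x,y)$ is well-founded. Fix disjoint $\bPi^1_1$ sets $C_0,C_1\subseteq\baire$ that no Borel set separates. Choose nonempty trees $W_i(z)$, continuous in $z$, that are well-founded exactly when $z\in C_i$. By a map of trees we mean one preserving length and extension. Let $F(x,z,w)$ say that $w$ codes a label $i\in\{0,1,2\}$ together with
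\begin{itemize}
\item a map $W_i(z)\to W_{1-i}(z)$, if $i<2$;
\item a real $y$ and maps $T(x,y)\to W_0(z)$ and $T(x,y)\to W_1(z)$, if $i=2$.
\end{itemize}
This is a closed condition. So there are trees $S(x,z)$, continuous in $(x,z)$, with $[S(x,z)]=\{w:F(x,z,w)\}$. We claim that $x\in A$ if and only if branches of the trees $S(x,z)$ can be chosen in a Borel way in $z$. Then $x\mapsto\bigsqcup_z\s Y(S(x,z))$ gives a continuous reduction of $A$ to $\csp(\s D)$.

Suppose $x\notin A$. An ill-founded tree has no map into a well-founded tree, so for $z\in C_i$ the only possible label is $i$. A Borel choice of branches would therefore separate $C_0$ from $C_1$.

Suppose instead that $T(x,y)$ has rank $\alpha<\omega_1$. Give ill-founded nodes rank $\infty$. The minimum of $\alpha$ and the rank of a node is a Borel function of the tree. So we can map a tree of rank at most $\alpha$ into any tree of at least the same rank in a Borel way: recursively send each child of $s$ to the first child of the image of $s$ whose rank is at least as large. If $W_0(z)$ and $W_1(z)$ both have rank at least $\alpha$, use the label $2$. Otherwise one of them has rank below $\alpha$, and we map the one of smaller rank into the other.
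\end{proof}

\subsection{Slow refutations}

The gadget in the next proof has an output variable and a sequence of levels of inputs. If all the inputs are restricted, then generically so is the output. If only finitely many levels are restricted, the output remains free. The inputs are themselves outputs of further gadgets.

\begin{thm}\label{slow}
If some finite instance survives $K(\s D)$ rounds but does not survive all rounds, then $\s D$ codes branches.
\end{thm}
\begin{proof}
Let $P_i$ be the set of pairs $(U_j(x),U_{j+1}(x))$, where $j\geq i$ and $x$ is a variable of any finite instance. These sets are nonempty, they decrease with $i$, and they have at most $3^{|D|}$ elements. So $P_i=P_{i+2}$ for some $i\leq K(\s D)-2$. Call this set $P$, and call its elements types. By hypothesis there is a type $(A_0,\emptyset)$ with $A_0\neq\emptyset$. For each type $p$ we can fix a finite instance $\s X$, a variable $x$, and $j\geq i$ such that
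\begin{equation}\label{types}
p=(U_{j+2}(x),U_{j+3}(x)),\qquad (U_j(y),U_{j+1}(y))\in P\mbox{ for all }y\in X.
\end{equation}
Let $m\geq2$ bound the sizes of all the unfoldings $\s T_y$ in these finitely many instances.

For each type, fix also a computable sequence $(s_n,v_n)\in m^n\times T_x$ such that, for all $s\in m^{<\omega}$ and $v\in T_x$, some $n$ has $s\subseteq s_n$ and $v_n=v$. Put $y_n=\rho(v_n)$. List the variables of $\s T_{y_n}$ over $y_n$ as $u_{n,l}$ for $l<m_n$, and call its other variables the \textbf{inputs of level $n$}. All these data depend on the type, which will be clear from context.

\medskip\noindent\emph{The instance.}
We define a countable tree of nodes $t$, each with a type $(A_t,B_t)$. The root is the empty sequence and has type $(A_0,\emptyset)$. A node $t$ has a child $t\fr(n,u)$ for each $n$ and each input $u$ of level $n$. This child has type
\[(U_j(\rho(u)),U_{j+1}(\rho(u))),\]
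computed from the data for the type of $t$. A node $((n_0,u_0),\dots,(n_{k-1},u_{k-1}))$ is \textbf{alive} for a tree $S$ if some $s\in S$ of length $k$ has $s(q)\leq n_q$ for all $q<k$.

Let $\Omega$ be the product of one copy of $m^\omega$ for each node. The variables of $\s Y(S)$ are the triples $(t,v,\xi)$, where $t$ is a node, $v\in T_x$, and $\xi\in\Omega$. For fixed $t$ and $\xi$, the triples with $v$ over $x$ are identified to a single variable $o(t,\xi)$, the output. When $t$ is understood, let $\xi^{n,l}$ be the result of overwriting the first $n+1$ digits of $\xi(t)$ with $s_n\fr l$. For all $t$ and $\xi$ we impose the following constraints.
\begin{enumerate}
\item[(C1)] The constraints of $\s T_x$ on the variables $(t,v,\xi)$, and the unary constraints $(t,v,\xi)\in U_{j+1}(\rho(v))$.
\item[(C2)] For each $n$, the constraints of $\s T_{y_n}$, with $(t,v_n,\xi^{n,l})$ in place of $u_{n,l}$ and $o(t\fr(n,u),\xi)$ in place of each input $u$.
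\item[(C3)] If $t$ is not alive, the unary constraint $o(t,\xi)\in B_t$.
\end{enumerate}
The unary relations used here are definable by Lemma \ref{unfold}. The instance is $\Delta^1_1$ uniformly in $S$. It is locally countable because the maps $\xi\mapsto\xi^{n,l}$ are finite-to-one.

\medskip\noindent\emph{From a solution to a branch.}
Let $f$ be a Borel solution of $\s Y(S)$. Call $t$ \textbf{bad} if $f(o(t,\xi))\notin B_t$ for nonmeager many $\xi$. The root is bad, and bad nodes are alive by (C3). We claim that every bad node has a bad child.

Suppose no child of $t$ is bad. Let $v\in T_x$, and suppose $f(t,v,\xi)=d$ for comeager many $\xi$ in a basic open set $O$. Say $O$ restricts the coordinate $t$ by requiring $s\subseteq\xi(t)$. Choose $n$ with $s\subseteq s_n$ and $v_n=v$. The maps $\xi\mapsto\xi^{n,l}$ are continuous and open, and they send $O$ into $O$. So there is $\xi\in O$ with
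\[f(t,v,\xi^{n,l})=d\quad\mbox{and}\quad f(o(t\fr(n,u),\xi))\in U_{j+1}(\rho(u))\]
for all $l<m_n$ and all inputs $u$ of level $n$. Also $d\in U_{j+1}(y_n)$ by (C1). Thus (C2) and Lemma \ref{unfold}(c) give $d\in U_{j+2}(y_n)$.

It follows that, for comeager many $\xi$, the solution $v\mapsto f(t,v,\xi)$ of $\s T_x$ is within $U_{j+2}$. It is constant over $x$, so Lemma \ref{unfold}(c) gives $f(o(t,\xi))\in U_{j+3}(x)=B_t$. Hence $t$ is not bad, and the claim is proved.

Starting at the root, repeatedly pass to the first bad child. The levels $n$ along this path form a sequence $c\in\baire$. All nodes on the path are alive, so the finitely branching tree $\{s\in S:(\forall q<|s|)\;s(q)\leq c(q)\}$ is infinite. Its leftmost branch is a branch of $S$. For a Borel solution of $\bigsqcup_z\s Y(S_z)$, the set of $z$ for which a given node is bad is Borel \cite[Theorem 16.1]{Kechris}. So this branch is a Borel function of $z$.

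\medskip\noindent\emph{From a branch to a solution.}
Let $b\in[S]$. Call a node $((n_0,u_0),\dots,(n_{k-1},u_{k-1}))$ \textbf{free} if $n_q\geq b(q)$ for all $q<k$. Free nodes are alive. We define $f$ by recursion on the nodes, maintaining that
\begin{itemize}
\item $f(o(t,\xi))$ depends only on the coordinates $\xi(t')$ with $t'\subsetneq t$;
\item $f(o(t,\xi))\in A_t$, and $f(o(t,\xi))\in B_t$ if $t$ is not free.
\end{itemize}
This takes care of (C3). At the root, use a constant value from $A_0$. Given $a=f(o(t,\xi))$, we must define $f(t,v,\xi)$ and the outputs of the children of $t$ so that (C1) and (C2) hold at $t$. Note that $a$ does not change when $\xi$ is replaced by $\xi^{n,l}$.

Suppose first that $t$ is not free, so $a\in U_{j+3}(x)$. By Lemma \ref{unfold}(c), choose a solution $g$ of $\s T_x$ within $U_{j+2}$ that equals $a$ over $x$, and set $f(t,v,\xi)=g(v)$. For each $n$, use (c) again to choose a solution of $\s T_{y_n}$ within $U_{j+1}$ that equals $g(v_n)$ over $y_n$. Assign its value at each input $u$ to $o(t\fr(n,u),\xi)$. This value lies in $B_{t\fr(n,u)}$, as required.

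Now suppose $t$ is free, so $a\in U_{j+2}(x)$. Choose a consistent $L\subseteq U_{j+1}$ with $L(x)=\{a\}$, and put $N=b(|t|)$. We claim there are solutions $\ip{g_s:s\in m^N}$ of $\s T_x$, and solutions $h_{n,c}$ of $\s T_{y_n}$ for $n<N$ and $c\in m^{N-n-1}$, all within $L$, such that
\begin{equation}\label{match}
g_{s_n\fr l\fr c}(v_n)=h_{n,c}(u_{n,l})\quad\mbox{for all }l<m_n.
\end{equation}
Consider the bipartite graph joining each pair $(n,c)$ to the strings $s_n\fr l\fr c$ with $l<m_n$. It is a forest. Indeed, the graph for $N+1$ consists of $m$ disjoint copies of the graph for $N$ and one new vertex with at most one neighbor in each copy. Choose a solution within $L$ at one vertex of each component and proceed outward. At each new vertex, (\ref{match}) prescribes a single value, which belongs to the relevant list $L(y_n)$. So Lemma \ref{unfold}(a) lets us continue, and the claim follows.

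Set $f(t,v,\xi)=g_{\xi(t)\res N}(v)$. This equals $a$ over $x$ and satisfies (C1). For $n<N$, let $c$ consist of the digits of $\xi(t)$ in positions $n+1,\dots,N-1$, and set
\[f(o(t\fr(n,u),\xi))=h_{n,c}(u).\]
This satisfies (C2) by (\ref{match}), and the value lies in $U_{j+1}(\rho(u))=B_{t\fr(n,u)}$.

For $n\geq N$, the variables $(t,v_n,\xi^{n,l})$ all have the same value $d=g_{s_n\res N}(v_n)$, which lies in $U_{j+1}(y_n)$. By Lemma \ref{unfold}(c), some solution of $\s T_{y_n}$ within $U_j$ equals $d$ over $y_n$. Use its values at the inputs as the outputs of the children of level $n$. These values lie in the sets $A_{t\fr(n,u)}$, which suffices because these children are free.

This completes the recursion. Every choice was made from a finite set determined by $t$, $a$, $N$, and $n$. Always taking the first option in a fixed ordering makes $f$ Borel jointly in $b$ and the variable. So a Borel choice of branches gives a Borel solution of $\bigsqcup_z\s Y(S_z)$.
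\end{proof}

\subsection{Unbounded width}

The remaining possibility is that an unsolvable instance survives forever. Here we use two theorems about finite structures.

\begin{enumerate}
\item[(B1)] If $\s D$ has bounded width, then singleton arc consistency solves its finite instances. That is, a finite instance that survives all rounds has a solution. This is due to Kozik \cite{Kozik}.
\item[(B2)] If $\s D$ does not have bounded width, then it pp constructs linear equations modulo some prime $p$, and hence $\s A_p$. This is the theorem of Barto and Kozik \cite{BK}; see \cite{survey}. By \cite{BOP}, the conclusion means that there are maps $g:\Z/p\Z\to D^k$ and $h:D^k\to\Z/p\Z$ with the following property. For each $r$-ary relation $R$ of $\s A_p$, some $R'\subseteq(D^k)^r$ is preserved by all polymorphisms of $\s D$ and satisfies $g(R)\subseteq R'$ and $h(R')\subseteq R$.
\end{enumerate}

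The usual reduction attached to a pp construction identifies variables, which may not be possible in a Borel way. We avoid this by the argument for cores in \cite[Section 3]{csp}.

\begin{prop}\label{unbounded}
If $\s D$ does not have bounded width, then $\s D$ codes branches.
\end{prop}
\begin{proof}
Replacing $\s D$ by its core changes neither its width nor which instances have Borel solutions. So assume every endomorphism of $\s D$ is a bijection. Take $p,g,h$ as in (B2), and let $G=\{g_1,\dots,g_k\}$ be the set of coordinate functions of $g$.

Let $R$ be an $r$-ary relation of $\s A_p$, and consider the power $\s D^R$, whose elements are the functions $R\to D$. Since $R$ projects onto $(\Z/p\Z)^2$ in any two coordinates, the elements $\gamma\circ\pi_l$ with $\gamma\in G$ nonconstant and $l\leq r$ are pairwise distinct. Call them $e_{l,\gamma}$. For each constant $\gamma\in G$ and each $l$, add a new element $e_{l,\gamma}$. Let $q$ send this new element to $\gamma\circ\pi_l$ and fix $D^R$ pointwise. Pulling back the relations of $\s D^R$ along $q$ gives a finite instance $\s H_R$.

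Every solution $\varphi$ of $\s H_R$ satisfies $\varphi=\varphi\circ q$. To see this, note that the constant functions form a copy of $\s D$, and they still do after one of them is replaced by a new element above it. The restrictions of $\varphi$ to these two copies are bijections onto $D$ that agree at all the other points. So they agree at the last point as well.

The restriction of $\varphi$ to $\s D^R$ is a polymorphism. Hence $(\varphi(e_{l,g_i}))_{l,i}$ is the result of applying a polymorphism to the tuples $g(\mathbf a)$, $\mathbf a\in R$, and it lies in $R'$. In the other direction, each $\mathbf a\in R$ gives a solution $w\mapsto q(w)(\mathbf a)$ of $\s H_R$, which sends $e_{l,\gamma}$ to $\gamma(a_l)$.

Given an instance $\s Y$ of $\s A_p$, form an instance $\s Y'$ of $\s D$ as follows. Start with $Y\times G$. For each constraint $(R,\mathbf y)$, attach a separate copy of $\s H_R$ with $(y_l,\gamma)$ in place of $e_{l,\gamma}$. A Borel solution $f$ of $\s Y$ gives a Borel solution of $\s Y'$ extending $(y,\gamma)\mapsto\gamma(f(y))$. A Borel solution $f'$ of $\s Y'$ gives the Borel solution
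\[y\mapsto h(f'(y,g_1),\dots,f'(y,g_k))\]
of $\s Y$. The construction is uniformly $\Delta^1_1$, preserves local countability, and commutes with disjoint unions. Since $\s A_p$ codes branches by Proposition \ref{linear} and Theorem \ref{slow}, so does $\s D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (1) implies (2) and (4) implies (5). By Theorem \ref{effective} and Corollary \ref{pi}, (2) implies (3) and (4).

Suppose (1) fails, so some unsolvable finite instance survives $K(\s D)$ rounds. If it does not survive all rounds, then $\s D$ codes branches by Theorem \ref{slow}. If it does, then $\s D$ does not have bounded width by (B1), and $\s D$ codes branches by Proposition \ref{unbounded}. In either case Lemma \ref{branches} shows that (3) and (5) fail for locally countable instances.
\end{proof}

\begin{cor}
There is an algorithm that decides, given $\s D$, whether $\csp(\s D)$ is $\bPi^1_1$ or $\bSigma^1_2$-complete.
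\end{cor}
\begin{proof}
Condition (2) of Lemma \ref{rounding}, for $k=K(\s D)$, is a finite check.
\end{proof}

\begin{cor}\label{counterexample}
The structure $\s D_3$ has bounded width, but it is not effectivizable and $\csp(\s D_3)$ is $\bSigma^1_2$-complete.
\end{cor}
\begin{proof}
Combine Proposition \ref{three} with Theorem \ref{main}.
\end{proof}

Three elements is the least possible, since bounded width structures on two elements are effectivizable \cite[Corollary 1.16]{csp}. Finally, in many cases the hard instances can be given bounded degree. By comparison, the linear systems built in \cite{GV} have variables of uncountable degree.

\begin{cor}
Suppose that $\s D$ does not have bounded width, or that $\s D$ has infinite depth and equality is definable in $\s D$. Then (3) and (5) of Theorem \ref{main} fail for instances of some bounded degree. This applies to $\s D_3$ and to linear equations over any finite field.
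\end{cor}
\begin{proof}
In the second case, the proof of Theorem \ref{main} shows that $\s D$ codes branches. By the effective Lusin--Novikov theorem, we can number the occurrences of each variable of $\s Y(S)$ in a $\Delta^1_1$ way, uniformly in $S$. Replace each variable $y$ by copies $(y,n)$ with the constraints $(y,n)=(y,n+1)$, and use $(y,n)$ for the $n$th occurrence. The new instances have bounded degree and still witness that $\s D$ codes branches.

In $\s A_p$, equality is defined by $E(x,x,x,y,y,y)$. The construction in Proposition \ref{unbounded} keeps degrees bounded, so the first case follows. In $\s D_3$, the constraints $Q(x,w,z)$, $Q(w,y,z)$, and $z\in\{0\}$ define $x=y$.
\end{proof}

We do not know whether bounded degree suffices for every structure of infinite depth.

\end{document}
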